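\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newenvironment{Proof}{\noindent\emph{Proof\ }}{\hfill$\square$\\}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\OO{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\N{\mathcal N}
\newcommand\fa{\mathfrak a}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ht{\operatorname{Ht}}
\newcommand\Bl{\mathrm{Bl}}

\begin{document}

\title{Rational points on $\PP^n$ blown up at $n+3$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In 1989 Manin \cite{FMT,BM} proposed a law for the rational points of a smooth projective variety $Y$ of Fano type over a number field $F$. As refined by Peyre \cite{P1}, it predicts the following, once a small exceptional set is removed and provided there is no Brauer--Manin obstruction:
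\begin{itemize}
\item the number of points of anticanonical height at most $B$ is asymptotic to $cB(\log B)^{\operatorname{rk}\Pic Y-1}$,
\item $c=\alpha\beta\,\tau(Y(\A))$, where $\alpha$ is a volume attached to the effective cone, $\beta=\#H^1(F,\Pic\bar Y)$ and $\tau$ is the Tamagawa measure, and
\item the points are equidistributed in $Y(\A)$ with respect to $\tau$.
\end{itemize}

A natural test is the blow-up of $\PP^n$ at points in general position. For $n\ge5$ this is of Fano type for up to $n+3$ points and no more \cite{Mu,CT,AM}. The extreme case is also the first that has moduli. Here we prove all three statements for $n+3$ points, for every $n\ge2$, over every number field, and with any Galois action on the points. The proof also covers the small modifications of the blow-up. Among them, in each even dimension $2m$, is the Fano variety of $(m-1)$-planes in a smooth intersection of two quadrics in $\PP^{2m+2}$ that contains a rational $m$-plane.

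With at most $n+1$ points the blow-up is toric and \cite{BT} applies. For $n+2$ rational points de la Bret\`eche treated $n=2,3$ over $\Q$ \cite{B1,B2}; see \cite{BD,HL} for more on $n=2$. For $n+3$ points I know of no earlier asymptotic formula when $n\ge3$. When $n=2$ we are dealing with quartic del Pezzo surfaces containing a line. For smooth quartic del Pezzo surfaces over number fields the literature, surveyed in \cite{Ta}, has one non-split example \cite{BB} and bounds of the right order in the presence of a conic bundle \cite{BS}. There are also versions over function fields \cite{DLTT,Ta}.

We regard the blow-up as a moduli space of rank two bundles on $\PP^1$ with a line chosen at each of $n+3$ points. With the bundle held fixed, counting the lines is a lattice point problem on a product of copies of $\PP^1$. This is tractable when every line has positive logarithmic height. An elementary transformation at a marked point \emph{reverses the sign} of that height, so we can always arrange for it to be nonnegative. What remains is to average over the bundles, which is an adelic volume computation. Near the walls, where some height vanishes, we get only an upper bound. It has the right order of magnitude, which suffices, but we obtain no error term.

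\medskip
\noindent\textbf{Acknowledgements.}
The description by parabolic bundles is due to Bauer \cite{Ba} and Mukai \cite{Mu}, and counting with all heights at once is Peyre's idea \cite{P2}. Dividing a count among several models of a del Pezzo surface occurs in \cite{B1,BB,Ta}. I also borrow Bhargava's averaging over fundamental domains \cite{Bh}, the height integrals of \cite{CLT}, Margulis's non-divergence argument \cite{Ma}, and Ekedahl's sieve \cite{Ek,Po} in a form close to \cite{BH}.

\section{$\Bl_\Sigma\PP^n$}

Fix $n\ge2$ and put $k=n+3$. Let $\Sigma=\operatorname{Spec}A\subset\PP^1_F$ be reduced of length $k$, with closed points $\sigma_i=\operatorname{Spec}A_i$ of degrees $d_i$, for $1\le i\le r$. A parabolic bundle is a rank two bundle $E$ on $\PP^1$ with a line $\ell=(\ell_i)\subset E|_\Sigma$. Let $\N$ be the smooth $n$-dimensional stack of those of degree 1, with the scalar automorphisms divided out. It has a universal bundle, since $\chi(E)=3$ is prime to the rank. Throughout,
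\begin{quote}
\emph{$Y$ is a smooth projective variety over $F$ which is open in $\N$, with complement of codimension at least two.}
\end{quote}

The basic example is the locus where $E\cong\OO(1)\oplus\OO$, at most one of the $k$ geometric lines lies in $\OO(1)$, and no subbundle $\OO$ contains $k-1$ of them. If no line lies in $\OO(1)$ then $(E,\ell)$ is an extension with class in $H^1(\OO(1-k))$, giving a point of $\PP^n$ off the Veronese image of $\Sigma$. Allowing one line into $\OO(1)$ inserts the exceptional divisors, so this $Y$ is $\Bl_\Sigma\PP^n$ \cite{Ba}. Every reduced subscheme of $\PP^n_F$ of length $n+3$ in linearly general position arises in this way. Indeed it lies on a unique rational normal curve, which is $\PP^1_F$ because it has divisors of degrees $n$ and $n+3$.

More generally $Y$ may be any moduli space of stable parabolic bundles, for generic Galois invariant weights, of geometric Picard number $k+1$. (We shall see that this is the Picard number of $\N$, so no divisor is missing.) Over $\bar F$ these moduli spaces are the small $\Q$-factorial modifications of the blow-up \cite{Ba,Mu}.

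For $n=2m$ the weights $\frac12$ give such a $Y$ which is Fano \cite{Ca}. Now take a smooth intersection of two quadrics in $\PP^{2m+2}$. By \cite[Theorem 1.5]{AC} each $m$-plane in it determines a birational map from the Fano variety of $(m-1)$-planes to $\PP^n$, unique up to projectivities, which is an isomorphism in codimension one onto the blow-up at $n+3$ points in linearly general position. If the $m$-plane is rational then the variety has rational points, and the map descends to $F$. Fano varieties isomorphic in codimension one are isomorphic, so this variety too is one of our $Y$.

Let $(\E,\mathcal L)$ be the universal family on $Y\times\PP^1$. Writing $\Pic Y$ additively, put
$$
T_0=-\det R\Gamma(\End_0\E),\qquad T_i=N_{A_i/F}\Hom(\mathcal L_i,\E|_{\sigma_i}/\mathcal L_i)\quad(1\le i\le r).
$$
The tangent space of $Y$ is $H^1$ of the kernel of $\End_0E\to\Hom(\ell,E|_\Sigma/\ell)$, so
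\begin{equation}\label{K}
-K_Y=T_0+T_1+\dots+T_r.
\end{equation}

For $J\subset\{1,\dots,r\}$ the elementary transformation $E^J$ is the kernel of $E\to\bigoplus_{i\in J}E|_{\sigma_i}/\ell_i$. Its line at $\sigma_i$, for $i\in J$, is the kernel of $E^J|_{\sigma_i}\to E|_{\sigma_i}$. Twist it to have degree 0 or 1, and call $J$ even or odd accordingly. This is an isomorphism of moduli stacks, so it gives another universal family on $Y$, with classes $T_i^J$ satisfying (\ref{K}). Sub and quotient are exchanged at the points of $J$, so
\begin{equation}\label{flip}
T^J_i=-T_i\ \ (i\in J),\qquad T^J_i=T_i\ \ (i\notin J,\ i\ge1),\qquad T^J_0=T_0+2\sum_{i\in J}T_i.
\end{equation}

Fix $J$ and drop it from the notation. Let $E_0$ be $\OO\oplus\OO$ or $\OO(1)\oplus\OO$ according to the parity, and let $G=\operatorname{Aut}(E_0)/\mathbb G_m$. Thus $G=PGL_2$ or $\mathbb G_a^2\rtimes\mathbb G_m$. Let $P=\operatorname{Res}_{A/F}\PP^1$ be the variety of lines in $E_0|_\Sigma\cong A^2$, and let $V\subset Y$ be the open set where $E\cong E_0$. There is a $G$-torsor
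$$
\pi\colon P^\circ\to V,
$$
where $P^\circ\subset P$ is open with complement of codimension at least two. It is Zariski locally trivial, being induced from an $\operatorname{Aut}(E_0)$-torsor.

If $J$ is even then $\Theta=Y\setminus V$ is the divisor of the canonical section $\theta$ of $-\det R\Gamma(\E(-1))$. It is geometrically integral, since this is so in the stack of bundles on $\PP^1$. Grothendieck--Riemann--Roch gives $T_0=4\Theta$.

If $J$ is odd then $Y\setminus V$ has codimension at least two. Let $D_i$ be the divisor on which some conjugate of $\ell_i$ lies in $\OO(1)$. On $V$ the bundle $\E$ is an extension of $M_0\boxtimes\OO$ by $M_1\boxtimes\OO(1)$. With $M=M_0-M_1$ we read off
\begin{equation}\label{odd}
T_0=2M,\qquad T_i=2D_i-d_iM.
\end{equation}
Removing the $D_i$ from $P$ leaves an affine space. So $\Pic\bar Y=\Pic^G\bar P$ is free on $M$ and the $k$ geometric components of the $D_i$. Hence $\beta=1$, the $L$-function of $\Pic\bar Y$ is $\zeta_F\zeta_A$, and $\Pic Y$ has basis $M,D_1,\dots,D_r$. Taking $J=\emptyset$ in (\ref{odd}) and using (\ref{flip}), we see that for every $J$ the $T_i^J$ span a subgroup of index $2^{r+1}$.

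Let $\fa=\Hom(\Pic Y,\R)$, with coordinates $a_i=a(T_i^J)$. The Lebesgue measure normalised by $\Hom(\Pic Y,\mathbb Z)$ is
\begin{equation}\label{da}
da=2^{-r-1}da_0\cdots da_r.
\end{equation}
Define a cone $C_J\subset\fa$ by $a_1,\dots,a_r\ge0$, together with $a(\Theta)\ge0$ if $J$ is even, or $a(D_i)\ge0$ for all $i$ if $J$ is odd. Since $k>2$, the function $a(-K_Y)$ is positive on $C_J\setminus0$.

Finally let $U\subset Y$ be the open set where every elementary transformation of even degree, at any subset of the $k$ geometric points, is a twist of the trivial bundle. Its complement consists of $2^{k-1}$ divisors; for $n=2$ these are the sixteen lines. For every $J$ the set $U$ lies in $V$ and misses the $D_i$, as one sees in the odd case by transforming at one more geometric point.

\begin{Theorem}\label{main}
Let $H$ be the height and $\tau$ Peyre's Tamagawa measure associated with any adelic metric on $-K_Y$. For every continuous function $\phi$ on $Y(\A)$,
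$$
\sum_{x\in U(F),\ H(x)\le B}\phi(x)=\Big(\alpha\int_{Y(\A)}\phi\,d\tau+o(1)\Big)B(\log B)^r\qquad(B\to\infty).
$$
Here $\alpha$ is Peyre's constant. It equals $\frac{n+2}{2(n+1)\,r!}$ if some $d_i$ is odd, and $\frac{n+3}{2(n+1)\,r!}$ otherwise.
\end{Theorem}

\begin{Proof}
Choose adelic metrics on a basis of $\Pic Y\otimes\Q$ that includes $-K_Y$. The logarithmic heights form a map $h\colon Y(F)\to\fa$. For $\Phi\in C_c(\fa\times Y(\A))$ put
$$
N(a,\Phi)=e^{-a(-K_Y)}\!\!\sum_{x\in U(F)}\!\Phi(h(x)-a,x),\qquad I(\Phi)=\int\Phi(u,x)e^{u(-K_Y)}du\,d\tau(x).
$$
The remaining sections prove the following.

\begin{Lemma}\label{all}
\emph{(a)} $N(a,\Phi)$ is bounded for $a$ within a bounded distance of $C_J$.

\emph{(b)} $N(a,\Phi)\to I(\Phi)$ as $a\to\infty$ in any closed cone whose nonzero points are interior to $C_J$.
\end{Lemma}

The $C_J$ have disjoint interiors. We claim that their union $C$ is the dual of the effective cone. Given $a$, we can choose $J$ by (\ref{flip}) so that $a_1,\dots,a_r\ge0$. If $a$ is nonnegative on effective divisors, then $a\in C_J$. The same argument shows that $h(U(F))$ is within a bounded distance of $C$, because heights are bounded below off an effective divisor.

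Conversely let $a$ be interior to $C_J$ and let $D$ be effective. As $D(\A)$ is closed and $\tau$-null, (b) gives points $x\notin D$ with $h(x)=ta+O(1)$ for all large $t$. Thus $a(D)\ge0$, proving the claim.

By definition, then, $\alpha=\frac1{r!}\int_Ce^{-a(-K_Y)}da$. By (\ref{da}) an even cone contributes $2^{-r-1}$ to this integral. An odd cone is given by $a_i\ge\max(0,-d_ia_0/2)$ for $i\ge1$, and contributes $2^{-r-1}(1+\frac2{k-2})$. Half of the $J$ are even if some $d_i$ is odd, and none are otherwise. This gives the stated values.

Take $\psi\in C_c(\fa)$ with $\psi\ge0$ and $\int\psi=1$. Let $\Phi_t(u,x)=\psi(u)\phi(x)1_{u(-K_Y)\le t}$. The Lemma applies to $\Phi_t$, whose discontinuities form a null set. The sum in the Theorem equals
$$
\int_\fa e^{a(-K_Y)}N\big(a,\Phi_{\log B-a(-K_Y)}\big)\,da.
$$
The region $a(-K_Y)\le1$ contributes $O(1)$. Elsewhere write $a=(\log B-t)b$ with $b(-K_Y)=1$. Then $da=(\log B-t)^rdt\,db$, and the slice of $C$ has $db$-volume $\alpha$. The integrand vanishes unless $t$ is bounded below and $b$ lies in a fixed compact set, and by (a) it is $O(Be^{-t})$. For $b\notin C$ it vanishes once $B$ is large. By (b) and dominated convergence the integral, divided by $B(\log B)^r$, tends to
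$$
\alpha\int_\R e^{-t}I(\Phi_t)\,dt=\alpha\int\phi\,d\tau.
$$
\end{Proof}

For five rational points in the plane this gives the familiar value $\alpha=1/180$.

\section{$(\PP^1)^k$}

We need to count points of $P$ uniformly in the choice of metric. Absolute values are normalised so that the product formula holds. At each place $w$ of $A_i$ use the standard norm on $A_{i,w}^2$ (Hermitian or sup), normalised in the same way, and let $\|\cdot\|$ be their product. For $\gamma=(\gamma_i)\in GL_2(\A_A)$ and $\ell_i=[y]\in\PP^1(A_i)$ set
$$
h_\gamma(\ell_i)=\log\frac{\|\gamma_iy\|^2}{|\det\gamma_i|},\qquad\lambda_i(\gamma)=\min_{\ell_i}h_\gamma(\ell_i),\qquad\Ht\gamma=\prod_w\frac{\|\gamma_w\|^2}{|\det\gamma_w|_w}.
$$
The last uses operator norms, and $\lambda_i\ge-\log\Ht\gamma$. For $\ell\in P(F)$ we regard $h_\gamma(\ell)$ as a vector in $\R^r$. For $b\in\R^r$ write $e^b=e^{b_1+\dots+b_r}$. Let $m_0$ be the probability measure on $P(\A)$ defined by the standard norms, and let $c_P$ be the Tamagawa volume of $P(\A)$. The residue field at a finite place $v$ of $F$ is $\mathbb F_v$, of order $q_v$.

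\begin{Lemma}\label{lat}
\emph{(a)} Distinct lines in $A_i^2$ satisfy $h_\gamma(\ell_i)+h_\gamma(\ell_i')\ge0$. The number with $h_\gamma\le b_i$ is $O(1+e^{b_i})$, uniformly in $\gamma$.

\emph{(b)} Let $\Phi$ vary in a bounded equicontinuous family of functions on $\R^r\times P(\A)$ with common compact support. As $\min_i(b_i+\lambda_i(\gamma))\to\infty$ we have, uniformly,
$$
e^{-b}\sum_{\ell\in P(F)}\Phi(h_\gamma(\ell)-b,\gamma\ell)=2^{-r}c_P\int\Phi(u,\ell)e^u\,du\,dm_0(\ell)+o(1).
$$
\end{Lemma}

\begin{Proof}
(a) The chordal distances $|\gamma y\wedge\gamma y'|_w/\|\gamma y\|_w\|\gamma y'\|_w$ are at most 1. Their product is $\exp(-\frac12h_\gamma(\ell_i)-\frac12h_\gamma(\ell'_i))$. This gives the inequality. It also shows that at a fixed finite place the points $\gamma_w\ell_i$ with $h_\gamma\le b_i$ are $e^{-b_i}$-separated, which gives the bound.

(b) By reduction theory, up to a scalar,
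\begin{equation}\label{red}
\gamma=\omega\cdot\operatorname{diag}(s^{-1},s)\cdot\gamma_0.
\end{equation}
Here $\gamma_0\in GL_2(A)$, the real numbers $s_i\ge1$ act at the infinite places, and $\omega$ lies in a fixed compact set, with $|\det\omega_i|=1$. Then $\lambda_i=-2[A_i:\Q]\log s_i+O(1)$. Define $\rho_i$ by $2[A_i:\Q]\log\rho_i=b_i$.

Let $W$ be the variety of vectors in $A^2$ with no zero component. The function $\Phi((2\log\|y_i\|)_i,[y])$ on $W(\A)$ has compact support modulo $A^\times$. So it equals $\sum_{\xi\in A^\times}f(\xi y)$ for some $f\in C_c(W(\A))$. Our sum is
$$
\sum_{(y',y'')\in W(F)}f\big(\omega(y'/\rho s,\ sy''/\rho)\big).
$$
This runs over the points of a fixed lattice in a box of volume $\asymp e^b$, primitive outside a fixed finite set of places. The sides are $\asymp\rho_is_i$ and $\asymp\rho_i/s_i$, and they all tend to infinity.

If primitivity is imposed only at primes of norm at most $z$, we have a Riemann sum. A prime $\mathfrak p$ of $A_i$ divides a proportion $O(N\mathfrak p^{-2})$ of the points with $y_i''\ne0$, and the points with $y_i''=0$ are negligible. So the larger primes remove a proportion $O(1/z)+o(1)$. Hence the left side in (b) is $\int f+o(1)$, uniformly by compactness. This limit does not depend on $\gamma$. For $\gamma=1$ it is given by Schanuel's theorem, in the form \cite{P1} that points of $\PP^1$ have density $\frac12e^udu$ times Tamagawa measure.
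\end{Proof}

\begin{Lemma}\label{sieve}
Fix a closed $Z\subset P$ of codimension at least two, and $\eta,K>0$. Let $L\to\infty$ with
$$
|b|\le KL,\qquad b_i+\lambda_i(\gamma)\ge\eta L,\qquad\log\Ht\gamma\le KL.
$$
For $q_v>z$, where $z$ is large and fixed, let $Z_v\subsetneq P_{\mathbb F_v}$ be closed of bounded degree. Suppose that for $v$ outside a set $S'$ of at most $KL$ places, $Z_v$ has codimension at least two, and that if moreover $q_v>K$ then $\gamma_v=1$ and $Z_v$ is the reduction of $Z$.

Then the number of $\ell\in P(F)$ with $h_\gamma(\ell)=b+O(1)$ such that $\gamma_v\ell$ reduces into $Z_v$ for some $q_v>z$ is
$$
O\Big(e^b\Big(\frac1z+\sum_{v\in S',\,q_v>z}\frac1{q_v}\Big)\Big)+o(e^b).
$$
Only the last term depends on $\eta$ and $K$.
\end{Lemma}

\begin{Proof}
Use the box of the previous proof, viewed in $\OO_F^{2k}$ by a choice of basis. Its sides lie between $\rho$ and $\rho^{O(1)}$, where $\log\rho\asymp L$. A subvariety over $\mathbb F_v$ of bounded degree and codimension $j$ contains the reductions of a proportion $O((q_v^{-1}+\rho^{-1})^j)$ of its points. This deals with $v\in S'$, with $q_v\le\rho$, and with any bounded number of further places.

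For the rest, fix two coprime polynomials vanishing on the affine cone over $Z$. By (\ref{red}), $\log\Ht\gamma_0=O(L)$. So a scalar multiple of $\gamma_0^{-1}$ has integral entries all of whose conjugates are at most $\rho^{O(1)}$. Composing with it gives coprime polynomials on the box, with coefficients of size $\rho^{O(1)}$, which both vanish modulo any offending $v$. It is therefore enough to prove the following.

\emph{Take boundedly many polynomials $f_j$ over $\OO_F$, of bounded degree, with coefficients of size $\rho^{O(1)}$, and with no common factor over $F$. There is a set of $O(1)$ primes such that, outside a proportion $O(1/\rho)$ of the box, the values $f_j(y)$ have no other common prime of norm greater than $\rho$.}

We use induction on the number of variables. A nonzero integer of size $\rho^{O(1)}$ has $O(1)$ such primes, which settles the case of no variables. In general write $y=(\hat y,y_*)$. The ideal of the $f_j$ contains a nonzero polynomial $g(\hat y)$ of bounded degree and size $\rho^{O(1)}$, obtained by eliminating $y_*$ from two coprime combinations with bounded integer coefficients. Outside a proportion $O(1/\rho)$ of the $\hat y$ we have $g(\hat y)\ne0$, which leaves $O(1)$ possible primes $v$. If some $f_j(\hat y,\cdot)$ is nonzero modulo $v$, it vanishes modulo $v$ for a proportion $O(1/\rho)$ of the $y_*$. Otherwise $v$ divides the values at $\hat y$ of all coefficients of the $f_j$ as polynomials in $y_*$. These coefficients have no common factor, so the induction applies.
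\end{Proof}

\section{$\OO\oplus\OO$ and $\OO(1)\oplus\OO$}

From now on $J$ is fixed. Changing the metrics adds to $h$ a continuous function $\delta\colon Y(\A)\to\fa$ and multiplies $\tau$ by $e^{-\delta(-K_Y)}$. This does not affect the truth of Lemma \ref{all}, so we may choose the metrics.

Let $S$ be a finite set of places, containing the infinite ones, outside which all our constructions spread out. Give each $\E|_{\sigma_i}$ a continuous Hermitian metric at the infinite places and a locally constant family of lattices at the finite ones, coming from the model outside $S$. This metrises $T_1,\dots,T_r$. Give $T_0$ any metric coming from the model outside $S$, and give $-K_Y$ the product metric (\ref{K}). In the even case $\OO(\Theta)$ inherits a metric from $T_0$.

A point $p\in P^\circ(\A)$, with image $x=\pi(p)$, identifies $E_0$ with $\E_x$ up to scalars. It therefore gives an adelic norm $y\mapsto\|\gamma y\|$ on $A^2$, for some $\gamma=\gamma(p)\in GL_2(\A_A)$. We take $\gamma_v=1$ whenever $v\notin S$ and $p_v\in P^\circ(\OO_v)$. For $g\in G(\A)$, the norm at $gp$ is given by $\gamma(p)g^{-1}$.

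On $P^\circ$ the anticanonical bundle is $\pi^*(T_1+\dots+T_r)$. Its metric defines $G(F_v)$-invariant measures $m_v$ on $P^\circ(F_v)$, which we scale by the same local constants as for $m_0$. Put $m=\prod m_v$. Then $c_Pm$ is the Tamagawa measure of this metric, with convergence factors from $\zeta_A$.

Since $H^0(\End_0E_0)=\operatorname{Lie}G$ and $H^1(\End_0E_0)=0$, a basis of $\operatorname{Lie}G$ gives a nowhere vanishing section $\vartheta$ of $\pi^*T_0$. Set
$$
c(p)=-\sum_v\log\|\vartheta(p_v)\|_v .
$$
This is $G(F)$-invariant, and for rational $p$ it equals $h(\pi p)(T_0)$. Finally put
$$
S(x)=\{v\notin S:x_v\notin V(\OO_v)\},\qquad\nu_z(x)=\sum_{v\in S(x),\,q_v>z}q_v^{-1}.
$$

\begin{Lemma}\label{vol}
Let $f\in C_c(\R)$. Let $\phi$ be continuous on $Y(\A)$, or let $\phi=\exp(K\nu_z)$ for a constant $K$. Then
$$
c_P\,e^{-a_0}\!\int_{G(F)\backslash P^\circ(\A)}\!f(c(p)-a_0)\,\phi(\pi p)\,dm(p)=\frac12\int_\R f(u)e^udu\int_{Y(\A)}\phi\,d\tau+o(1).
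$$
If $J$ is odd there is no error, for any $a_0\in\R$. If $J$ is even the error tends to zero as $a_0\to\infty$, and it is bounded when $a_0$ is bounded below.
\end{Lemma}

\begin{Proof}
On $P^\circ$, (\ref{K}) is the determinant of the tangent sequence of $\pi$. Therefore
\begin{equation}\label{fub}
c_P\,dm=e^{c}\,d\tau_V\,dg.
\end{equation}
Here $\tau_V$ is the Tamagawa measure on $V(\A)$, and $dg$ is the right invariant Tamagawa measure on the fibre $G(F)\backslash G(\A)$.

If $J$ is odd then $G$ takes the convergence factor $\zeta_F^{-1}$, so $V$ takes $\zeta_F\zeta_A$. As $Y\setminus V$ has codimension at least two, $V(\A)$ has full measure in $Y(\A)$ and $\tau_V=\tau$. An element $g$ that scales the summand $\OO(1)$ by the id\`ele $t$ changes $c$ by $-2\log|t|$. Since $\mathbb G_a$ and $\mathbb G_m$ have Tamagawa number 1, the image of $dg$ is $\frac12dc$. The formula follows.

If $J$ is even then $V$ takes the convergence factor $\zeta_A$, and the fibres have volume $\tau(PGL_2)=2$. As $P^\circ$ has only constant units, $\vartheta$ is a constant times $\theta^4$. So $c=4\mu(x)$, where $\mu(x)=-\sum_v\log\|\theta(x_v)\|_v$ is bounded below. By approximation we may assume $\phi=\prod\phi_v\ge0$ where, for almost all $v$, $\phi_v=1$ on $V(\OO_v)$ and $\phi_v=1+O(q_v^{-1})$ elsewhere. The Laplace transform $\int\phi\,e^{-s\mu}d\tau_V$ is an Euler product, whose factor at almost every $v$ is
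$$
\zeta_{A,v}(1)^{-1}\int_{Y(F_v)}\phi_v\|\theta\|_v^s\,d\tau_v=1+q_v^{-1-s}+O(q_v^{-5/4})
$$
for $\operatorname{Re}s>-\epsilon_0$, with some fixed $\epsilon_0>0$. Indeed $V(\OO_v)$ contributes $1+O(q_v^{-2})$, by counting points of $P^\circ$ and $G$. The smooth points of $\Theta$ give the second term, by Lang--Weil. Its singular points go into the error, as one computes on a log resolution \cite{CLT}.

The transform is thus $\zeta_F(1+s)$ times a function holomorphic for $\operatorname{Re}s>-\epsilon_0$. Its residue at $0$ is $\int\phi\,d\tau$, by the definition of $\tau$. Apply the Wiener--Ikehara theorem to the image of $e^\mu\phi\,d\tau_V$ under $\mu$. It shows that the image of $\phi\,d\tau_V$ is asymptotic at $+\infty$ to $(\int\phi\,d\tau)\,d\mu$. Now use (\ref{fub}) and $2\,d\mu=\frac12dc$. The boundedness assertion follows, using convergence of the transform at $s=1$ for bounded $a_0$.
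\end{Proof}

Let $\Omega_a\subset G(F)\backslash P^\circ(\A)$ be the set where $|c(p)-a_0|\le c_1$, for a fixed large $c_1$. Then
\begin{equation}\label{mom}
\int_{\Omega_a}\exp(K\nu_0)\,dm\ll_Ke^{a_0}
\end{equation}
for $a$ as in Lemma \ref{all}(a). Also $\int(e^{\nu_z}-1)\,d\tau\to0$ as $z\to\infty$, since the local factors of $\int e^{\nu_z}d\tau/\tau(Y(\A))$ are $1+O(q_v^{-2})$.

\begin{Lemma}\label{typ}
Let $a\to\infty$ as in Lemma \ref{all}\emph{(b)}, and fix $\epsilon>0$. There are $\eta,K>0$ such that for large $z$, and then for large $a$, every point of $\Omega_a$ outside a set of measure $O(\epsilon e^{a_0})$ has a representative $p$ satisfying
\begin{itemize}
\item $\nu_z(x)\le\epsilon$ and $\#S(x)\le K|a|$,
\item $p_v\in P^\circ(\OO_v)$ for $v\notin S(x)$ with $q_v>K$,
\item $\log\Ht\gamma(p)\le K|a|$, and
\item $a_i+\lambda_i(\gamma(p))\ge\eta|a|$ for $1\le i\le r$.
\end{itemize}
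\end{Lemma}

\begin{Proof}
The bound on $\nu_z$ follows from Lemma \ref{vol} and the preceding remark. For the others write $p=gp^0$, where $p^0$ is a measurably chosen lift of $x$.

Suppose $J$ is odd. Discarding a set of small measure, we may keep $x$ and $p^0$ in compact subsets of $V(\A)$ and $P^\circ(\A)$. Modulo $G(F)$, $g$ is an element of a fixed compact set times a positive real element $t$ of $\mathbb G_m$. As $c(p)=a_0+O(1)$, we have $\log t=O(|a|)$. The first three conditions follow.

Suppose $J$ is even. Discarding a set of small measure, we may keep $g$ in a compact set. We have $\#S(x)\ll1+\mu(x)\ll|a|$. Restriction to a rational point of $\PP^1$ identifies $P^\circ$ with the part over $V$ of the bundle of projective frames of $\E$ at that point. This frame bundle exists over all of $Y$. Choose $p^0_v$ in a fixed compact subset of its $F_v$-points, integral for $v\notin S$. The induced isomorphism $\End_0E_0|_\Sigma\to\End_0\E|_\Sigma$ has a pole of bounded order along $\Theta$. Hence $\log\Ht\gamma(p^0)\ll1+\mu(x)$, and again the first three conditions follow.

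For the last condition fix $p^0$ and $i$. Choose a real one-parameter unipotent subgroup $u(s)$ of $G$ at one infinite place. In the odd case take translations by a section of $\OO(1)$ not vanishing on $\Sigma$. The flow $g\mapsto gu(s)$ preserves $c$, and it preserves the finite measure (\ref{fub}) on the fibre of $\Omega_a$ over $x$. For $\ell\in\PP^1(A_i)$ the function
$$
f_\ell(s)=\exp h_{\gamma(gu(s)p^0)}(\ell)
$$
is a positive polynomial of degree at most $4d_i$. It is constant only if $u$ fixes $g^{-1}\ell$ at the chosen place. In the even case this happens for no $\ell$, outside a null set of $g$. In the odd case it happens only for the line $\ell^\infty=\OO(1)|_{\sigma_i}$.

By Lemma \ref{lat}(a) the sets $\{f_\ell<1\}$ are disjoint. So for fixed $g$ and large $T$, no nonconstant $f_\ell$ is less than 1 on all of $[-T,T]$. Every component $I$ of $\{f_\ell<1\}\cap[-T,T]$ then has an endpoint where $f_\ell=1$. By Remez's inequality, $f_\ell<\epsilon'$ on a proportion $O(\epsilon'^{\,1/4d_i})$ of $I$. Sum over the components, average over $g$ and let $T\to\infty$. We conclude that outside a proportion $O(\epsilon'^{\,1/4d_i})$ of the fibre, $h_\gamma(\ell)\ge\log\epsilon'$ for every $\ell$ other than $\ell^\infty$.

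In the even case this gives $a_i+\lambda_i\ge a_i-O_\epsilon(1)$. In the odd case $h_\gamma(\ell^\infty)-\frac12d_ic(p)$ is unchanged by $G(\A)$, so it is bounded on our compact set of $x$. By (\ref{odd}),
$$
a_i+\lambda_i\ge\min\big(a_i,\,2a(D_i)\big)-O_\epsilon(1).
$$
In both cases the right side is at least $\eta|a|$, because $a$ stays in a closed cone interior to $C_J$.
\end{Proof}

\section{$\Bl_\Sigma\PP^n$ again}

To put the last two sections together we spread each rational point over the nearby adelic points that have the same underlying bundle.

Let $\mathcal P\to Y$ be the bundle whose fibre over $x$ is the variety of lines $\ell\subset\E_x|_\Sigma$. Let $R\subset\mathcal P$ be the open set where $(\E_x,\ell)$ is again a point of $Y$. Equivalently, $R$ parametrises pairs of points of $Y$ with an isomorphism, up to scalars, of their underlying bundles. It has two smooth projections $\mathsf s,\mathsf t\colon R\to Y$, interchanged by an involution and with a common diagonal section. A pair $(p,\ell)\in P^\circ\times P$ gives a point of $\mathcal P$ over $\pi(p)$. This lies in $R$ exactly when $\ell\in P^\circ$, and then $\mathsf t(p,\ell)=\pi(\ell)$.

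We choose nonnegative functions $\kappa_v\in C_c(R(F_v))$ such that
\begin{equation}\label{one}
\int_{P^\circ(F_v)}\kappa_v(p,p')\,dm_v(p)=1\qquad\text{for all }p'\in P^\circ(F_v).
\end{equation}
This is an integral over a fibre of $\mathsf t$, for the measure given by the metric on the relative anticanonical bundle $\mathsf s^*(T_1+\dots+T_r)$. For $v\in S$, take any nonnegative function of compact support that is positive on the compact diagonal $Y(F_v)$, and divide it by its fibre integral.

For $v\notin S$ let $n_v(x)$ be the proportion of the $\mathbb F_v$-points of $\mathcal P_x$ that lie in $R$. It is $1-O(q_v^{-1})$, and it is $1-O(q_v^{-2})$ if $x\in V(\OO_v)$. Enlarging $S$, we may assume $n_v\ge\frac12$. It depends only on the underlying bundle modulo $v$, so $n_v\circ\mathsf s=n_v\circ\mathsf t$ on $R(\OO_v)$. Thus $\kappa_v=n_v^{-1}1_{R(\OO_v)}$ satisfies (\ref{one}), and it also has integral 1 along the fibres of $\mathsf s$.

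Extend the $\kappa_v$ by zero to $\mathcal P(F_v)$ and put $\kappa=\prod\kappa_v$. Then
\begin{equation}\label{w}
\kappa(p,\ell)\ll w(x):=\prod_{v\notin S}n_v(x_v)^{-1}\ll\exp(O(\nu_0(x))).
\end{equation}

On $R$ the bundle $\mathsf s^*T_0=\mathsf t^*T_0$ has two metrics. So does $\mathsf t^*T_i$ for $i\ge1$: its own, and the one defined by the norm on $\E_x|_{\sigma_i}$. They agree on $R(\OO_v)$ for $v\notin S$. The logarithms of their ratios give a continuous function $\delta=(\delta_0,\dots,\delta_r)$ on $\prod_{v\in S}R(F_v)$. With $\gamma=\gamma(p)$ and $m_\gamma=\gamma^*m_0$, on the support of $\kappa$ we have
\begin{gather}
h(\pi\ell)=\big(c(p),h_\gamma(\ell)\big)+\delta(p,\ell)\qquad(\ell\in P^\circ(F)),\label{hh}\\
c(p')=c(p)+\delta_0(p,p'),\quad dm(p')=e^{-\delta_1-\dots-\delta_r}dm_\gamma(p')\qquad(p'\in P^\circ(\A)).\label{mm}
\end{gather}

\medskip
\noindent\emph{Proof of Lemma \ref{all}\ }
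We first count on $V$. Since $V(F)=G(F)\backslash P^\circ(F)$, unfolding and (\ref{one}) give
\begin{equation}\label{unf}
\sum_{x'\in V(F)}\Phi(h(x')-a,x')=\int_{G(F)\backslash P^\circ(\A)}\mathcal S(p)\,dm(p),
\end{equation}
where
$$
\mathcal S(p)=\sum_{\ell\in P^\circ(F)}\kappa(p,\ell)\,\Phi(h(\pi\ell)-a,\pi\ell).
$$
Put $b=(a_1,\dots,a_r)$. By (\ref{hh}), $\mathcal S$ is supported in $\Omega_a$ for a suitable $c_1$, and only lines with $h_\gamma(\ell)=b+O(1)$ contribute. If $a$ is within a bounded distance of $C_J$ then the $b_i$ are bounded below. So Lemma \ref{lat}(a) and (\ref{w}) give
\begin{equation}\label{dom}
\mathcal S(p)\ll w(x)\,e^b.
\end{equation}
Integrating by (\ref{mom}), and using $e^{a_0}e^b=e^{a(-K_Y)}$ and $U\subset V$, proves (a).

For (b), part (a) lets us approximate $\Phi$ uniformly. So we may assume that it depends on finitely many places, which we put in $S$. Define
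$$
\Psi(u_0,x)=\int_{\R^r}\Phi\big((u_0,u),x\big)e^u\,du,
$$
$$
\bar{\mathcal S}(p)=2^{-r}c_P\,e^b\int_{P^\circ(\A)}\kappa(p,p')\,\Psi(c(p')-a_0,\pi p')\,dm(p').
$$
By (\ref{mm}), $\bar{\mathcal S}$ is also supported in $\Omega_a$ and satisfies (\ref{dom}).

Fix $\epsilon<1$, take $z>1/\epsilon$ large, and let $p$ be as in Lemma \ref{typ}. Let $\mathcal S_z(p)$ be the sum obtained from $\mathcal S(p)$ by omitting the factors $\kappa_v$ with $q_v>z$, where we use (\ref{hh}) as the formula for $h(\pi\ell)$. The omitted product is $1+O(\epsilon)$ unless $(p_v,\ell)\notin R(\OO_v)$ for some $q_v>z$. Such $\ell$ are counted by Lemma \ref{sieve}, with $Z=P\setminus P^\circ$, $S'=S(x)$, $L=|a|$, and $Z_v$ the complement of $R$ in the fibre of $\mathcal P$ over $x_v$ modulo $v$. Therefore
$$
\mathcal S(p)-\mathcal S_z(p)\ll w(x)\,e^b\,(\epsilon+o(1)).
$$

Now $\mathcal S_z(p)$ is a sum of the kind in Lemma \ref{lat}(b). Its test function depends continuously on $c(p)-a_0$ and, at finitely many places, on the point $x_v\in Y(F_v)$ and an orthonormal projective frame of $\E_{x_v}|_\Sigma$. These range over a compact space, so the Lemma applies uniformly. In its main term translate $u$ by $(\delta_1,\dots,\delta_r)$ and use (\ref{mm}). The omitted $\kappa_v$ can be reinserted, as they have integral 1 along the fibres of $\mathsf s$. The result is
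$$
\mathcal S_z(p)=\bar{\mathcal S}(p)+o(e^b).
$$

The points excluded in Lemma \ref{typ} contribute $O(\epsilon^{1/2}e^{a(-K_Y)})$ to the integrals of $\mathcal S$ and $\bar{\mathcal S}$, by (\ref{dom}), (\ref{mom}) and Cauchy--Schwarz. Since $\epsilon$ is arbitrary, we may replace $\mathcal S$ by $\bar{\mathcal S}$ in (\ref{unf}) at a cost of $o(e^{a(-K_Y)})$. Integrating over $p$ first, by (\ref{one}), gives
$$
\int\bar{\mathcal S}\,dm=2^{-r}c_P\,e^b\int_{G(F)\backslash P^\circ(\A)}\Psi(c(p')-a_0,\pi p')\,dm(p').
$$
Approximate $\Psi$ by sums of products $f(u_0)\phi(x)$ and apply Lemma \ref{vol}, noting that $a_0\to\infty$ in the even case. The right side becomes
$$
e^{a(-K_Y)}\Big(2^{-r-1}\!\int\Phi(u,x)\,e^{u_0+\dots+u_r}\,du_0\cdots du_r\,d\tau(x)+o(1)\Big).
$$
By (\ref{da}) this is $e^{a(-K_Y)}(I(\Phi)+o(1))$.

This proves (b) with $V$ in place of $U$. The set $(Y\setminus U)(\A)$ is closed and $\tau$-null, so its indicator function has continuous majorants of arbitrarily small integral. Applying the result to these shows that the points of $V\setminus U$ are negligible.
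\hfill$\square$

\begin{thebibliography}{DLTT}\small
\bibitem[AC]{AC} C. Araujo and C. Casagrande, \emph{On the Fano variety of linear spaces contained in two odd-dimensional quadrics}, Geom. Topol. 21 (2017), arXiv:1602.02372.
\bibitem[AM]{AM} C. Araujo and A. Massarenti, \emph{Explicit log Fano structures on blow-ups of projective spaces}, Proc. London Math. Soc. 113 (2016).
\bibitem[BM]{BM} V. Batyrev and Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).
\bibitem[BT]{BT} V. Batyrev and Yu. Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. 7 (1998).
\bibitem[Ba]{Ba} S. Bauer, \emph{Parabolic bundles, elliptic surfaces and $SU(2)$-representation spaces of genus zero Fuchsian groups}, Math. Ann. 290 (1991).
\bibitem[BD]{BD} C. Bernert and U. Derenthal, \emph{Points of bounded height on quintic del Pezzo surfaces over number fields}, arXiv:2405.20293.
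\bibitem[Bh]{Bh} M. Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. 172 (2010).
\bibitem[B1]{B1} R. de la Bret\`eche, \emph{Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de degr\'e 5}, Duke Math. J. 113 (2002).
\bibitem[B2]{B2} R. de la Bret\`eche, \emph{R\'epartition des points rationnels sur la cubique de Segre}, Proc. London Math. Soc. 95 (2007).
\bibitem[BB]{BB} R. de la Bret\`eche and T. Browning, \emph{Manin's conjecture for quartic del Pezzo surfaces with a conic fibration}, Duke Math. J. 160 (2011).
\bibitem[BH]{BH} T. Browning and R. Heath-Brown, \emph{The geometric sieve for quadrics}, arXiv:2003.09593.
\bibitem[BS]{BS} T. Browning and E. Sofos, \emph{Counting rational points on quartic del Pezzo surfaces with a rational conic}, Math. Ann. 373 (2019).
\bibitem[Ca]{Ca} C. Casagrande, \emph{Rank 2 quasiparabolic vector bundles on $\PP^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics}, Math. Z. 280 (2015).
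\bibitem[CT]{CT} A.-M. Castravet and J. Tevelev, \emph{Hilbert's 14th problem and Cox rings}, Compos. Math. 142 (2006).
\bibitem[CLT]{CLT} A. Chambert-Loir and Yu. Tschinkel, \emph{Igusa integrals and volume asymptotics in analytic and adelic geometry}, Confluentes Math. 2 (2010).
\bibitem[DLTT]{DLTT} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, \emph{Homological stability and Manin's conjecture}, preprint (2025).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).
\bibitem[FMT]{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).
\bibitem[HL]{HL} R. Heath-Brown and D. Loughran, \emph{Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure}, preprint (2025).
\bibitem[Ma]{Ma} G. Margulis, \emph{On the action of unipotent groups in the space of lattices}, in Lie groups and their representations (Budapest, 1971), Halsted, 1975.
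\bibitem[Mu]{Mu} S. Mukai, \emph{Finite generation of the Nagata invariant rings in A-D-E cases}, RIMS preprint 1502 (2005).
\bibitem[P1]{P1} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem[P2]{P2} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, Lecture Notes in Math. 2276 (2021).
\bibitem[Po]{Po} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003).
\bibitem[Ta]{Ta} S. Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.
\end{thebibliography}

\end{document}
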